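\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\newcommand{\ze}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Ro}{\operatorname{Ro}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\begin{center}
{\Large\bf Superconducting Long-Range Order for Lattice Fermions\\[2mm]
without the $\pi$-Flux Condition}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

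\bigskip\noindent
{\bf Abstract:} We consider electrons on $\ze^d$ with a nearest-neighbour pairing interaction of
Bardeen-Cooper-Schrieffer type. Koma proved superconducting long-range order at strong coupling for $d\ge3$.
His proof applies to one particular hopping Hamiltonian, whose flux $\pi$ through every unit square makes the model
reflection positive. For the model without the intersite Coulomb term, we prove the long-range order at strong coupling for every
periodic, finite-range, time-reversal invariant hopping. This includes ordinary zero-flux hopping, non-bipartite hopping,
spin-orbit coupling and a small chemical potential. The result holds at low temperatures for $d\ge3$, and in the ground state
for $d\ge2$. We also show that the order parameter converges in the strong-coupling limit, uniformly in large volumes,
to that of the quantum XY model. The proof replaces infrared bounds by a Lee-Yang theorem for the pair fields and an
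induction on length scales.

\tableofcontents

\section{Introduction}

Our purpose is to prove superconducting long-range order for lattice electrons with a short-range pairing interaction and
a general band structure. The interaction moves an on-site pair of electrons to a neighbouring site. It is a
nearest-neighbour version of the Bardeen-Cooper-Schrieffer interaction \cite{BCS}. With ordinary hopping,
the model is that of Penson and Kolb \cite{PK}.

Koma \cite{Koma} proved long-range order for this interaction at strong coupling and low temperatures in dimensions $d\ge3$.
He used reflection positivity and infrared bounds \cite{DLS,KLS}. For fermions this method needs flux $\pi$ through every
unit square \cite{LiebFlux}, suitable boundary conditions and half filling. The flux can be generated by a classical gauge
field \cite{Koma2}, but the method does not reach ordinary hopping.

There are few results without spatial reflection positivity. Pairing order is known in ground states of the attractive Hubbard model
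on Lieb lattices; see \cite{GKY} and the references therein. The work closest to ours is that of Mishra and Senthilkumar \cite{MS}.
They prove N\'eel order, and hence pairing order in the attractive case, for the strongly coupled half-filled Hubbard model with
nearest-neighbour hopping. Their result covers ground states for $d\ge2$ and positive temperatures for $d\ge4$, and in some cases
non-periodic hopping. It leaves positive temperatures in $d=3$ open. Their model has an SU(2) pseudospin symmetry and no pair
hopping, so neither their theorem nor ours contains the other.

In this paper we remove the flux condition from Koma's theorem, for the model without the intersite Coulomb term.
The hopping may be any periodic, finite-range, time-reversal invariant matrix. We treat positive temperatures for $d\ge3$ and
ground states for $d\ge2$, and we identify the strong-coupling limit of the order parameter.

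The proof has three parts. An energy comparison with the XY model shows that the modulus of a block average of the pair field
is almost the same in all states of low free energy. A Lee-Yang theorem shows that the cost of twisting the phase of a weak
external pair field is a Dirichlet form. Together these allow us to pass a cheap twist from one external field to another.
We then superpose random translates of a cheap twist to make cheap twists on shorter and shorter scales, until they
vary faster than a block average can. This contradiction gives a stiffness of the phase, and the long-range order follows by induction
on the distance.

Two ideas come from \cite{MS}: to take order on finitely many scales from a spin model, and to use the stability of the fermion
partition function in the pair sources. Our induction is different from theirs. The proof of the Lee-Yang property combines the
semigroup argument for fermion determinants \cite{WLITH,Wei} with a contraction of Lieb-Sokal type \cite{LS}.
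Appendix~\ref{app:XY} uses duplicate variables in the manner of \cite{Ginibre,Gallavotti}; compare \cite{MMP} for classical rotators.
Appendix~\ref{app:loc} is a version of the construction of symmetry-breaking trial states \cite{KT}, here by weak measurements
as in \cite{Fau}. Section~\ref{sec:stiff} imitates the use of pseudo-Poincar\'e inequalities on groups \cite{CSC}.
Reflection positivity enters only through the theorem of Kennedy, Lieb and Shastry \cite{KLS} on the XY model.

\section{Model and main results}

Let $\Lambda=\{-L+1,\ldots,L\}^d$ with $d\ge2$, regarded as a torus. Let $a_{x,\sigma}$ be the fermion annihilation operators,
with $\sigma=\uparrow,\downarrow$, and let $n_{x,\sigma}=a_{x,\sigma}^\dagger a_{x,\sigma}$. We put
\[
\Gamma_x^+:=a_{x,\uparrow}^\dagger a_{x,\downarrow}^\dagger,\qquad \Gamma_x^-:=a_{x,\downarrow}a_{x,\uparrow},\qquad
P_x:=\Gamma_x^+\Gamma_x^-+\Gamma_x^-\Gamma_x^+ .
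\]
The operator $P_x$ projects onto the empty and the doubly occupied states at $x$, and it commutes with all $\Gamma_y^\pm$.
On its range $\Gamma_x^\pm$ are spin-$1/2$ operators $S_x^\pm$. The Hamiltonian is
\begin{multline}\label{H}
H=\sum_{x,y,\sigma,\tau}h_{x\sigma,y\tau}\,a_{x,\sigma}^\dagger a_{y,\tau}
-g\sum_{\{x,y\}:|x-y|=1}(\Gamma_x^+\Gamma_y^-+\Gamma_y^+\Gamma_x^-)\\
-\mu\sum_x(n_{x,\uparrow}+n_{x,\downarrow}-1)-U\sum_xP_x ,
\end{multline}
with $g>0$, $\mu\in\mathbb R$ and an optional on-site attraction $U\ge0$. We fix a positive integer $p$ which divides $2L$,
and assume the following about the hermitian matrix $h$.
\begin{itemize}
\item[(A1)] Its entries are at most $\kappa$ in modulus, and they vanish for $|x-y|_\infty>p$.
\item[(A2)] It commutes with the time reversal $\Theta$, where $(\Theta v)_{x\downarrow}=\overline{v_{x\uparrow}}$ and
$(\Theta v)_{x\uparrow}=-\overline{v_{x\downarrow}}$.
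\item[(A3)] For each coordinate vector $e$ there are signs $s_x=\pm1$ such that
$h_{(x+pe)\sigma,(y+pe)\tau}=s_xs_y\,h_{x\sigma,y\tau}$.
\end{itemize}
Every real spin-independent $h$ satisfies (A2). The order parameter is $O=\sum_xi(\Gamma_x^+-\Gamma_x^-)$.
Let $\langle\cdots\rangle_{\beta,B}$ be the Gibbs state of $H-BO$ on the Fock space. For $\beta=\infty$ we mean its
limit at fixed $\Lambda$. As in \cite{Koma}, we put
\[
m_{\rm LRO}^{(\Lambda)}:=\frac1{|\Lambda|}\sqrt{\langle O^2\rangle_{\beta,0}}\,.
\]

The reference system is the spin-$1/2$ XY model on $\ze^d$,
\begin{equation}\label{XY}
H_{\rm XY}=-\sum_{\{x,y\}:|x-y|=1}(S_x^+S_y^-+S_y^+S_x^-)-\mu\sum_x(2S_x^+S_x^--1).
\end{equation}
Let $\cG$ be the set of its translation invariant states of minimal energy density, and put
$m_0(\mu):=\max_{\omega\in\cG}|\omega(S_0^-)|$.

\begin{theorem}\label{main}
Let $d\ge2$, $p$, the ratio $\mu/g$ and $\varepsilon>0$ be given. There are positive numbers $\hat\kappa$, $\beta_{\rm c}$
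and $L_0$ with the following property. Suppose that $h$ satisfies {\rm(A1)--(A3)} with $\kappa/g\le\hat\kappa$, that $U\ge0$ and
$L\ge L_0$, and that
\begin{center}
either\quad $d\ge3$ and $\beta g\ge\beta_{\rm c}$,\qquad or\quad $\beta=\infty$.
\end{center}
Then
\begin{equation}\label{mainbound}
\bigl|m_{\rm LRO}^{(\Lambda)}-\sqrt2\,m_0(\mu/g)\bigr|\le\varepsilon .
\end{equation}
Moreover, $\langle O\rangle_{\beta,B}\ge[2m_0(\mu/g)-\varepsilon]\,|\Lambda|$ whenever $B|\Lambda|\ge g$.
\end{theorem}

Kennedy, Lieb and Shastry \cite{KLS} proved that, for $\mu=0$ and $d\ge2$, the ground states of (\ref{XY}) on even tori satisfy
$\liminf|\Lambda|^{-2}\sum_{x,y}\langle S_x^+S_y^-\rangle>0$. This implies $m_0(0)>0$; see Appendix~\ref{app:XY}.
Since a small chemical potential can be included in $h$, we obtain:

\begin{coro}\label{maincoro}
For $d\ge2$ and any $p$, there are positive $\hat\kappa$, $\beta_{\rm c}$ and $L_0$ such that
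$m_{\rm LRO}^{(\Lambda)}\ge m_0(0)>0$ for all $h$ satisfying {\rm(A1)--(A3)}, all $U\ge0$ and all $L\ge L_0$, provided that
$(\kappa+|\mu|)/g\le\hat\kappa$, and that either $d\ge3$ and $\beta g\ge\beta_{\rm c}$, or $\beta=\infty$.
\end{coro}

\noindent{\it Remarks:} (i) The gauge transformation $a_{x,\sigma}\to ia_{x,\sigma}$ on the odd sublattice turns the Hamiltonian
of \cite{Koma}, with Coulomb coupling $g'=0$, into (\ref{H}) with a real $h$, $p=2$ and $\mu=U=0$. It turns the staggered
order parameter of \cite{Koma} into $O$. In this gauge the model with ordinary hopping $h_{x\sigma,y\tau}=-\kappa\delta_{\sigma\tau}$
for $|x-y|=1$ is the Penson-Kolb model, and Corollary~\ref{maincoro} applies to it. Positive temperatures in $d=2$ are excluded
by the Mermin-Wagner argument \cite{MW}.

\noindent(ii) The theorem of \cite{Koma} also allows a small intersite Coulomb repulsion $g'$ when the flux is $\pi$. We do not cover
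$g'\ne0$, because we have no Lee-Yang theorem in that case. We do not treat weak coupling, non-periodic hopping or the excitation
spectrum. For larger $|\mu|$, Theorem~\ref{main} reduces superconductivity to the inequality $m_0(\mu/g)>0$, which we do not prove.
Our thresholds come from a compactness argument and are not explicit.

\section{Local order parameters and their responses}

From now on $g=1$ and $\kappa\le1$. Positive constants $C,c,C_1,\ldots$ depend only on $d,p,\mu$, unless we indicate otherwise. We write
$m_0=m_0(\mu)$, $T=1/\beta>0$, $\langle\cdots\rangle=\langle\cdots\rangle_{\beta,0}$ and $\|X\|_2=\langle X^\dagger X\rangle^{1/2}$.
The excess free energy of a state $\varphi$ with entropy $S(\varphi)$ is
\[
\cE(\varphi):=\varphi(H)-TS(\varphi)+T\log\Tr e^{-\beta H}\ge0 .
\]

Put $N=2L/p$ and $\T=(\ze/N\ze)^d$. Let $r$ be a large integer, to be chosen later. For $x\in\T$, let $\Phi_x$ be the average of
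$\Gamma_y^-$ over the sites $y\in px+[0,pr)^d$. Then $\|\Phi_x\|\le1$, and
\begin{equation}\label{Lip}
\|\Phi_x-\Phi_{x'}\|\le2/r\quad\mbox{for neighbours } x,x'\in\T .
\end{equation}
By (A3), every translation of $\T$ is implemented on the $\Phi_x$ by a unitary operator which commutes with $H$.
A {\it field} is a function $\zeta:\T\to\mathbb C$. We write
\[
|\zeta|_1:=\sum_x|\zeta_x|,\qquad(\zeta,m):=\Rea\sum_x\overline{\zeta_x}\,m_x,\qquad
A_\zeta:=\frac12\sum_x(\zeta_x\Phi_x^\dagger+\overline{\zeta_x}\,\Phi_x).
\]

We use two ways of coupling a field to the system. The {\it static response} consists of
\[
F(\zeta):=T\log\frac{\Tr e^{-\beta(H-A_\zeta)}}{\Tr e^{-\beta H}}
\]
and the Gibbs state $\langle\cdots\rangle_\zeta$ of $H-A_\zeta$. The {\it equal-time response}, which is needed only for $d=2$, consists of
\[
F(\zeta):=\log\langle e^{A_\zeta}\rangle,\qquad
\langle X\rangle_\zeta:=\langle e^{A_\zeta/2}Xe^{A_\zeta/2}\rangle/\langle e^{A_\zeta}\rangle .
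\]
In both cases we put
\[
m_x(\zeta):=\langle\Phi_x\rangle_\zeta,\qquad c_x(\zeta):=\langle\Phi_x^\dagger\Phi_x\rangle_\zeta-|m_x(\zeta)|^2\ge0 .
\]
Both functions $F$ are invariant under translations and under $\zeta\to e^{i\alpha}\zeta$. They are convex along each ray, and
they satisfy $F(0)=0\le F(\zeta)\le|\zeta|_1$. For the static response, the variational principle gives
\begin{equation}\label{varp}
F(\zeta)\ge\varphi(A_\zeta)-\cE(\varphi)\quad\mbox{for every state }\varphi,
\end{equation}
with equality for $\varphi=\langle\cdots\rangle_\zeta$. Consequently,
\begin{equation}\label{stat}
F(\zeta')\ge F(\zeta)+(\zeta'-\zeta,m(\zeta)),\qquad\cE(\langle\cdots\rangle_\zeta)\le|\zeta|_1 .
\end{equation}
The equal-time response has similar properties.

\begin{lemma}\label{lem:eq}
For the equal-time response and $\|\zeta\|_\infty,\|\zeta'\|_\infty\le1$, one has
\begin{equation}\label{eqconv}
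F(\zeta')\ge F(\zeta)+(\zeta'-\zeta,m(\zeta))-C(\|\zeta\|_\infty|\zeta|_1+\|\zeta'\|_\infty|\zeta'|_1).
\end{equation}
If $\beta$ is large enough, depending on the finite system, then for all such $\zeta$,
\begin{equation}\label{eqcost}
\cE(\langle\cdots\rangle_\zeta)\le C\|\zeta\|_\infty|\zeta|_1+N^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $A:=A_\zeta=\sum_{y\in\Lambda}A_y$ and $A_{\zeta'}=\sum_yA_y'$ as sums of on-site terms. Terms at different sites commute, and
$\sum_y\|A_y\|^2\le\|\zeta\|_\infty|\zeta|_1$. The positive operators $e^{A_y'}$ and $e^{A_y/2}e^{A_y'-A_y}e^{A_y/2}$ agree to first order.
Hence the first is at least $e^{-C(\|A_y\|^2+\|A_y'\|^2)}$ times the second. We multiply these inequalities over $y$ and apply Jensen's
inequality in the state $\langle\cdots\rangle_\zeta$. This gives (\ref{eqconv}).

For $\beta=\infty$, the operator $X=\frac12(e^{A/2}He^{-A/2}+e^{-A/2}He^{A/2})$ has the ground-state energy as its expectation in
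$\langle\cdots\rangle_\zeta$. The first-order terms in $X-H$ cancel, and the $U$-term commutes with $A$. Hence
$\|X-H\|\le C\sum_y\|A_y\|^2$. At fixed $\Lambda$, the limit $\beta\to\infty$ is uniform in $\|\zeta\|_\infty\le1$, and (\ref{eqcost}) follows.
\end{proof}

\section{Lee-Yang property}

\begin{pro}\label{pro:LY}
Let $\beta_1,\ldots,\beta_k\ge0$, and let $\mathbb H\subset\mathbb C$ be an open half-plane with $0$ on its boundary.
If all the numbers $z_{j,y}$ and $\overline{w_{j,y}}$ belong to $\mathbb H\cup\{0\}$, then
\begin{equation}\label{Z}
\Tr\prod_{j=1}^k\exp\Bigl[-\beta_jH+\sum_{y\in\Lambda}(z_{j,y}\Gamma_y^++w_{j,y}\Gamma_y^-)\Bigr]\ne0 .
\end{equation}
\end{pro}

\begin{proof}
By the U(1) symmetry we may take $\mathbb H=\{\Rea z>0\}$. Call an entire function {\it stable} if it has no zeros when all its variables
are in $\mathbb H$, or if it vanishes identically. By the theorems of Hurwitz and Gauss-Lucas, stability is preserved by locally uniform limits,
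by setting a variable to zero, and by differentiating a polynomial.

Let $H_1$ be the quadratic Hamiltonian with matrix $h_1=h-\mu$. Let $G$ be a product of factors $e^{-sH_1}$ with real $s$, and of factors
$1+z\Gamma_y^+=e^{z\Gamma_y^+}$ and $1+w\Gamma_y^-=e^{w\Gamma_y^-}$, each with its own variable. We first show that $\Tr G$ is stable.
Since variables may be set to zero afterwards, we may assume that the product contains the block
$\prod_y(1+w_y\Gamma_y^-)\prod_y(1+z_y\Gamma_y^+)$, with $y$ running over $\Lambda$.

Conjugation by $G$ preserves the linear span $V$ of the $a_{y,\sigma}$ and $a_{y,\sigma}^\dagger$. Let $\mathcal U$ be its restriction to $V$.
Antisymmetrized products identify the algebra of all operators with the exterior algebra of $V$. The trace of the conjugation is therefore
\[
\Tr G\;\Tr G^{-1}=\det(1+\mathcal U).
\]
Write an element of $V$ as
$\sum_y(u_{y\uparrow}a_{y,\uparrow}^\dagger+u_{y\downarrow}a_{y,\downarrow}^\dagger+v_{y\uparrow}a_{y,\downarrow}-v_{y\downarrow}a_{y,\uparrow})$,
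and let $\Pi_y$ be the projection onto the site $y$. By (A2) and the anticommutation relations, the three kinds of factors send $(u,v)$ to
\[
(e^{-sh_1}u,\,e^{sh_1}v),\qquad(u+z\Pi_yv,\,v),\qquad(u,\,v+w\Pi_yu).
\]
The first map preserves $\Rea\langle u,v\rangle$. The other two increase it by $\Rea z\,\|\Pi_yv\|^2$ and $\Rea w\,\|\Pi_yu\|^2$.
Suppose that all the variables are in $\mathbb H$ and that $\mathcal U(u,v)=-(u,v)$. Then all the increments vanish, and the block above forces
$v=0$ and $u=0$. Thus $\det(1+\mathcal U)\ne0$, and $\Tr G$ is stable.

Next, if $P=P_0+P_1z+P_2w+P_3zw$ is stable and $s>0$, then so is
\[
P_0+sP_3=\partial_z\bigl[zP(z,s/z)\bigr]_{z=0}.
\]
We may therefore replace two adjacent factors $1+z\Gamma_x^+$ and $1+w\Gamma_y^-$ by $1+s\Gamma_x^+\Gamma_y^-$, or by $1+s\Gamma_y^-\Gamma_x^+$
in the other order. The case $x=y$ is allowed. By the Lie product formula, the trace (\ref{Z}) is a locally uniform limit of traces obtained in this way,
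after identifying and rescaling variables. So it is stable, also after some variables have been set to zero. It is positive when all variables vanish,
and the assertion follows.
\end{proof}

\begin{coro}\label{coro:LY}
Consider either response. Let $b,b'\ge0$ be fields with $\|b+b'\|_\infty\le1$, let $\theta:\T\to[-1,1]$, and let $0\le t\le1$.
\begin{itemize}
\item[{\rm(a)}] There are numbers $\mathcal C_{xy}(b)\ge0$ such that the form
$\cD_b(\theta):=\frac12\sum_{x,y}\mathcal C_{xy}(b)(\theta_x-\theta_y)^2$ satisfies
\begin{equation}\label{Taylor}
\Bigl|F(be^{it\theta})-F(b)+\frac{t^2}2\cD_b(\theta)\Bigr|\le Ct^3|b|_1 .
\end{equation}
\item[{\rm(b)}] The number $m_x(be^{it\theta}+b')$ is zero or has its argument in $[-t,t]$.
\item[{\rm(c)}] $c_x(be^{it\theta}+b')\le2c_x(b+b')+Ct^3$.
\item[{\rm(d)}] If $\theta$ is an indicator function, then $F(be^{\pm i\alpha\theta})$ is non-increasing in $\alpha\in[0,\pi]$.
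\end{itemize}
\end{coro}

\begin{proof}
Both responses are built from traces (\ref{Z}). Insert $\Gamma_y^+$, $\Gamma_{y'}^-$ or $\Gamma_y^+\Gamma_{y'}^-$ at one place in such a trace,
and divide by the trace without insertion. Call the results $u$, $v$ and $G$. Under the hypothesis of Proposition~\ref{pro:LY}, one has
$1+\alpha u+\alpha'v+\alpha\alpha'G\ne0$ for $\alpha,\overline{\alpha'}\in\mathbb H\cup\{0\}$. Hence
\begin{equation}\label{half}
v,\ \overline u\ \mbox{ and }\ \overline{f(\alpha')}\ \mbox{ lie in the closure of }\mathbb H,\quad\mbox{where }
f(\alpha'):=\frac{u+\alpha'G}{1+\alpha'v}.
\end{equation}
The differential of $F$ is $(d\zeta,\hat m(\zeta))$. Here $\hat m=m$ for the static response, and
\[
\hat m_x=\int_0^1ds\,\langle e^{sA_\zeta}\Phi_xe^{(1-s)A_\zeta}\rangle/\langle e^{A_\zeta}\rangle
\]
for the equal-time response. Suppose that the non-zero values of $\zeta$ lie in an open half-plane. By (\ref{half}), $m_x(\zeta)$ and $\hat m_x(\zeta)$
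then lie in the convex cone generated by these values. This proves (b). Since
\begin{equation}\label{dF}
\partial_{\theta_x}F(be^{i\theta})=b_x\Ima\bigl[e^{-i\theta_x}\hat m_x(be^{i\theta})\bigr],
\end{equation}
it also proves (d). Further, (\ref{dF}) vanishes at $\theta=0$, and it is non-negative when $\theta$ is a small positive multiple of the indicator of a point
$y\ne x$. So the Hessian of $F(be^{i\theta})$ at $\theta=0$ has non-negative off-diagonal entries $\mathcal C_{xy}(b)$. Its row sums vanish by the U(1)
symmetry. Hence $\partial_t^2F(be^{it\theta})=-\cD_b(\theta)$ at $t=0$.

Now replace $\zeta$ by $be^{it\theta}+b'$ and $\overline\zeta$ by $be^{-it\theta}+b'$, with complex $t$ in the disk $|t|<3/2$.
By (\ref{half}), the functions $u$, $v$ and $f(1)$ are holomorphic in $t$ and have non-negative real parts. For the insertions that we use, they are bounded by
an absolute constant at $t=0$. Carath\'eodory's inequality bounds them, and hence $G$, for $|t|\le5/4$. In particular
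$|\partial_tF(be^{it\theta})|\le C|b|_1$ there, and Cauchy's estimate gives (\ref{Taylor}).

For imaginary $t$, all the sources are non-negative. Then (\ref{half}) shows that $u$, $v$ and $G$ are real. Using all half-planes which contain
$1$ and $i$, we also obtain
\[
0\ge\Ima f(-i)=\frac{uv-G}{1+v^2}.
\]
The continuation $c(t)$ of $c_x(be^{it\theta}+b')$ is an average of terms $G-uv$. It is thus bounded for $|t|\le5/4$, and it is non-negative on
both the real and the imaginary axis. It follows that $c'(0)=0$ and $c(t)\le c(t)+c(it)\le2c(0)+Ct^3$ for $0\le t\le1$.
\end{proof}

We will use three evident properties of $\cD_b$. It is a quadratic form, it is covariant under translations, and
$\cD_b(\phi\circ\theta)\le q^2\cD_b(\theta)$ if the function $\phi$ has Lipschitz constant $q$.

\section{Rigidity of the amplitude}\label{sec:rigid}

The following property of the XY model is proved in Appendix~\ref{app:XY}.

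\begin{pro}\label{pro:XY}
Every ergodic $\omega\in\cG$ satisfies $|\omega(S_0^-)|=m_0$. If $\Phi^{(\ell)}$ is the average of $S_y^-$ over a cube of side $\ell$, then
$\omega(\Phi^{(\ell)\dagger}\Phi^{(\ell)})\to m_0^2$ as $\ell\to\infty$, uniformly in $\omega\in\cG$.
\end{pro}

Let $X$ be a hermitian polynomial in finitely many $\Gamma_y^\pm$, and let $X_y$ be its translates. We regard $X$ also as an observable of the XY model.

\begin{lemma}\label{lem:comp}
For any $a>\max_{\omega\in\cG}\omega(X)$ there is $\lambda>0$ with the following property. If $\kappa,T\le\lambda$, if $W\subset\Lambda$ is a cube of side
at least $1/\lambda$, and if $\cE(\varphi)\le\lambda|W|$, then $\sum_{y\in W}\varphi(X_y)\le a|W|$.
\end{lemma}

\begin{proof}
Let $W$ have side $\ell$. Let $H_W^0$ consist of the $g$-terms and the $\mu$-terms of $H$ inside $W$, with free boundary conditions. Let $E_W$ be its lowest
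eigenvalue on the subspace where all $P_y=1$. We show in Appendix~\ref{app:vac} that
\begin{equation}\label{vac}
H_W^0\ge E_W+c\sum_{y\in W}(1-P_y).
\end{equation}
Let $\varphi'$ be the product of an eigenstate for $E_W$ with the restriction of $\varphi$ to the complement of $W$. Its entropy is at least
$S(\varphi)-|W|\log4$, and it minimizes the $U$-terms in $W$. Hence $\cE(\varphi')\ge0$ gives
\[
\varphi(H_W^0)\le E_W+\cE(\varphi)+C(\kappa+T+1/\ell)|W| .
\]
Suppose that the lemma fails along a sequence $\lambda\to0$. We average the states over the translations by $y\in W$ and take a weak$^*$ limit point.
By the last two inequalities, the limit has $P_y=1$ and minimal energy density. It is therefore a state $\omega\in\cG$ with $\omega(X)\ge a$, which is a contradiction.
\end{proof}

\paragraph{Choice of parameters.}
Let $\eta\in(0,1)$. By Proposition~\ref{pro:XY}, in any ergodic $\omega\in\cG$ the operators $\Phi_x$ and $\Phi_x^\dagger$ are close in mean square to
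$\omega(S_0^-)$ and its conjugate, uniformly in $\omega$, when $r$ is large. By the ergodic decomposition \cite{BR}, we can thus choose $r\ge2/\eta$ such that
$\omega(X)\le\eta^2/(2p^d)$ for all $\omega\in\cG$ and for the positive operators
\[
X=|\Phi_0^\dagger\Phi_0-m_0^2|\qquad\mbox{and}\qquad X=(\Phi_0-\Phi_x)^\dagger(\Phi_0-\Phi_x),\quad x\in\ze^d .
\]
Lemma~\ref{lem:comp} gives $\lambda>0$ such that, for $\kappa,T\le\lambda$,
\begin{equation}\label{I1}
\sum_{x\in W}|\varphi(\Phi_x^\dagger\Phi_x)-m_0^2|\le\eta|W|
\end{equation}
whenever $W\subset\T$ is a cube of side at least $1/\lambda$ and $\cE(\varphi)\le\lambda|W|$. We next choose a large number $K\ge1$, and then a
large integer $R_0$. By the same lemma and periodicity,
\begin{equation}\label{I2}
\bigl|\|\Phi_x\|_2^2-m_0^2\bigr|\le\eta,\qquad\|\Phi_x-\Phi_y\|_2\le\eta\quad\mbox{for }|x-y|_\infty\le R_0,
\end{equation}
if $\kappa$, $T$ and $1/N$ are small enough. Throughout the paper the parameters are chosen in the order
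\[
\eta;\qquad r,\ \lambda;\qquad K;\qquad R_0;\qquad\kappa,\ T,\ N,
\]
each depending on the earlier ones. For $d=2$ we finally fix the finite system and take $\beta\ge N^2$ so large that (\ref{eqcost}) holds.

If $m_0=0$, Theorem~\ref{main} follows at once from (\ref{I2}); see the end of Section~\ref{sec:LRO}. We assume $m_0>0$ until then.

\medskip
For $R_0\le R\le N$, an {\it $R$-field} is a non-negative combination of indicator functions of cubes in $\T$ with sides at least $R$.
An $R$-field satisfies $\|b\|_\infty\le|b|_1/R^d$. The next lemma, proved in Appendix~\ref{app:loc}, replaces two averaged pair fields by classical random variables.

\begin{lemma}\label{lem:loc}
Let $b_\pm$ be $R$-fields with $|b_\pm|_1=1$, and put $\Psi_\pm=\sum_xb_{\pm,x}\Phi_x$. Let $k\ge\min\{1,R^{d-5/2}\}$ for the static response,
and let $k=K$ for the equal-time response. There are random variables $\psi_\pm\in\mathbb C$ and $Y\ge0$ with $|\psi_\pm|\le1$ such that
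\begin{gather}
\bigl|\E\,\overline{\psi_a}\psi_{a'}-\langle\Psi_a^\dagger\Psi_{a'}\rangle\bigr|\le\eta\quad(a,a'=\pm),\qquad\E Y\le\eta k,\label{loc1}\\
F(\xi_+b_++\xi_-b_-)\ge\Rea(\overline{\xi_+}\psi_++\overline{\xi_-}\psi_-)-Y\quad\mbox{for all }|\xi_\pm|\le k.\label{loc2}
\end{gather}
\end{lemma}

In particular, $|\psi_+|\le F(kb_+)/k+Y/k$ by the U(1) symmetry. Both $|\psi_+|$ and $F(kb_+)/k$ lie in $[0,1]$, so we obtain
\begin{equation}\label{lower}
[F(kb_+)/k]^2\ge\|\Psi_+\|_2^2-3\eta .
\end{equation}
By convexity along rays, (\ref{lower}) extends to all $k\ge K$ for the equal-time response.

Consider a pair $(b,b')$ of non-negative fields, and write $\tilde b=b+b'$. We call the pair {\it $\epsilon$-rigid} for a given response if
$\|\tilde b\|_\infty\le1$ and $2/r\le\epsilon$, and if the following bounds hold for all $\delta\in[0,1]$ and all fields with $|\zeta_x|,|\zeta_x'|\le\tilde b_x$:
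\begin{gather}
F(b+\delta b')\ge(m_0-\epsilon)|b+\delta b'|_1,\label{R1}\\
\sum_x\tilde b_x\,|\langle\Phi_x^\dagger\Phi_x\rangle_\zeta-m_0^2|\le\epsilon|\tilde b|_1,\label{R2}\\
F(\zeta')\ge F(\zeta)+(\zeta'-\zeta,m(\zeta))-\epsilon|\tilde b|_1 .\label{R3}
\end{gather}
We have $|m_x|\le m_0+|\langle\Phi_x^\dagger\Phi_x\rangle_\zeta-m_0^2|/m_0$. Hence (\ref{R2}), and (\ref{R3}) with $\zeta'=0$, imply
\begin{equation}\label{upper}
F(b'')\le m_0|b''|_1+C\epsilon|\tilde b|_1\quad\mbox{for }0\le b''\le\tilde b .
\end{equation}
We call a pair of $R$-fields {\it admissible} if
\begin{align*}
&|b|_1\ge\min\{1,R^{d-5/2}\}\ \mbox{ and }\ |\tilde b|_1\le R^{d-1/5}&&\mbox{for the static response},\\
&|b|_1\ge K\ \mbox{ and }\ |\tilde b|_1\le R^{1/4}&&\mbox{for the equal-time response}.
\end{align*}

\begin{lemma}\label{lem:rigid}
An admissible pair satisfies {\rm(\ref{R2})}, {\rm(\ref{R3})} and {\rm(\ref{upper})} with $\epsilon=\eta$. If, in addition,
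$\|\Phi_x-\Phi_y\|_2\le\epsilon_1$ for all $x,y$ in the support of $\tilde b$, then it is $C(\eta+\epsilon_1)$-rigid.
\end{lemma}

\begin{proof}
We have $\|\tilde b\|_\infty\le R^{-1/5}$, so (\ref{R3}) follows from (\ref{stat}) or (\ref{eqconv}). By (\ref{stat}) or (\ref{eqcost}), the states
$\langle\cdots\rangle_\zeta$ have excess free energy at most $\lambda R^d$. Applying (\ref{I1}) to each cube gives (\ref{R2}).
Finally, take $b_+$ proportional to $b+\delta b'$. Then $\|\Psi_+\|_2\ge m_0-\eta/m_0-\epsilon_1$ by (\ref{I2}), and (\ref{lower}) gives (\ref{R1}).
\end{proof}

\section{Transfer of a twist}

A twist $\theta$ which is cheap for the field $b$ can be passed to other fields, even if they are stronger or have a larger support.
The reason is that the twisted state keeps its full amplitude, and so it is a good trial state for the new field.

\begin{pro}\label{pro:transfer}
There is a constant $C_1\ge1$ with the following property. Let $0<t\le1$, let $(b,b')$ be $t^6$-rigid for either response, and let $\theta:\T\to[-1,1]$.
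Then there are $\theta':\T\to[-1,1]$ and a field $\zeta$ with $|\zeta_x|\le\tilde b_x$ such that
\begin{gather}
\sum_xb_x(\theta_x-\theta_x')^2\le C_1\bigl[\cD_b(\theta)+t|\tilde b|_1\bigr],\label{T1}\\
\cD_{b''}(\theta')\le\cD_b(\theta)+C_1t|\tilde b|_1\quad\mbox{for all }0\le b''\le\tilde b,\label{T2}\\
|\theta_x'-\theta_y'|\le C_1t\quad\mbox{for neighbours }x,y,\label{T3}\\
\sum_x\tilde b_x\,\bigl|m_x(\zeta)-m_0e^{it\theta_x'}\bigr|\le C_1t^3|\tilde b|_1 .\label{T4}
\end{gather}
\end{pro}

\begin{proof}
Put $\hat b=b+t^3b'$, $\zeta=be^{it\theta}+t^3b'$ and $m_x=m_x(\zeta)$. By Corollary~\ref{coro:LY}(b), $m_x(\hat b)\ge0$.
From (\ref{R1}), and (\ref{R3}) with $\zeta'=0$, we get $\sum_x\hat b_x[m_0-m_x(\hat b)]\le2t^6|\tilde b|_1$.
Since $m_0^2-s^2\le2m_0(m_0-s)$ for real $s$, this and (\ref{R2}) give
\[
\sum_x\hat b_xc_x(\hat b)\le5t^6|\tilde b|_1,\qquad\mbox{and hence}\qquad\sum_x\tilde b_xc_x(\hat b)\le5t^3|\tilde b|_1 .
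\]
By Corollary~\ref{coro:LY}(c),
\[
\bigl||m_x|^2-m_0^2\bigr|\le|\langle\Phi_x^\dagger\Phi_x\rangle_\zeta-m_0^2|+2c_x(\hat b)+Ct^3 .
\]
Using (\ref{R2}) again, we obtain $\sum_x\tilde b_x\bigl||m_x|-m_0\bigr|\le Ct^3|\tilde b|_1$.

Let $\theta_x'$ be the point of $[-1,1]$ nearest to $\Ima m_x/(m_0t)$. Then (\ref{T3}) follows from (\ref{Lip}).
The argument $\alpha$ of $m_x$ lies in $[-t,t]$, where we take $\alpha=0$ if $m_x=0$. Therefore
\[
|t\theta_x'-\alpha|\le|\Ima m_x/m_0-\alpha|\le\bigl||m_x|-m_0\bigr|/m_0+t^3 .
\]
So $|m_x-m_0e^{it\theta_x'}|\le2\bigl||m_x|-m_0\bigr|+t^3$, which proves (\ref{T4}).

Put $\Delta=(\zeta,m)-F(\zeta)$. By (\ref{R3}), (\ref{Taylor}) and (\ref{R1}),
\[
F(\zeta)\ge F(be^{it\theta})-2t^3|\tilde b|_1\ge m_0|b|_1-\frac{t^2}2\cD_b(\theta)-Ct^3|\tilde b|_1 .
\]
We evaluate $(\zeta,m)$ by (\ref{T4}) and obtain
\begin{equation}\label{Delta}
\Delta+m_0\sum_xb_x[1-\cos t(\theta_x-\theta_x')]\le\frac{t^2}2\cD_b(\theta)+Ct^3|\tilde b|_1 .
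\end{equation}
Here $\Delta\ge-t^6|\tilde b|_1$ by (\ref{R3}), and $1-\cos s\ge s^2/4$ for $|s|\le2$. This gives (\ref{T1}). Finally, (\ref{R3}) and (\ref{T4}) yield
\[
F(b''e^{it\theta'})\ge m_0|b''|_1-\Delta-Ct^3|\tilde b|_1 .
\]
Together with (\ref{upper}), (\ref{Taylor}) and (\ref{Delta}), this gives (\ref{T2}).
\end{proof}

\section{Stiffness of the phase}\label{sec:stiff}

We fix the constants
\[
M:=2^{4(d+14)},\qquad M':=12dM,\qquad\gamma:=\frac1{256C_1},\qquad\rho_0:=\frac1{64d^2M^d},
\]
and a number $t>0$ so small that
\begin{equation}\label{tchoice}
C_1t\,(1+3^dM^{9/4})\le\gamma\rho_0,\qquad 2C_2t\le\gamma\rho_0 .
\end{equation}
Here $C_2$ is the constant in (\ref{cheap}) below. None of these depends on $\eta$. We take $R_0$ to be a power of $M$.
In this section we make the following hypothesis on an integer $D\ge R_0$ with $M'D\le N$:
\begin{equation}\label{hyp}
\mbox{every admissible pair whose support has diameter at most $M'D$ is $t^6$-rigid.}
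\end{equation}
Distances are measured in the norm $|\cdot|_\infty$ on $\T$.

\subsection{Twists within one cube}

Let $W\subset\T$ be a cube of side $R$. We define the roughness of $\theta$ on the scale $s\le R$ by
\[
\Ro_s(\theta):=\max_{e,\ 1\le q\le s}\ \frac1{|W|}\sum_{x:\ x,\,x+qe\in W}(\theta_{x+qe}-\theta_x)^2,
\]
where $e$ runs over the coordinate vectors. Its square root is a seminorm, which is at most twice the root mean square of $\theta$ on $W$.
Splitting a step into at most $M$ shorter steps, and changing one coordinate at a time, we obtain, respectively,
\begin{equation}\label{rough}
\Ro_{Ms}(\theta)\le M^2\Ro_s(\theta),\qquad\Var_W(\theta)\le d^2\Ro_R(\theta).
\end{equation}
Here $\Var_W$ is the variance for the uniform measure on $W$.

\begin{lemma}\label{lem:Poincare}
Assume {\rm(\ref{hyp})} and consider the static response. Let $R=M^k$ satisfy $R_0\le R\le M'D/3$, and put $b=R^{-5/2}\one_W$.
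If $|\theta|\le1$ and $\cD_b(\theta)\le\gamma\rho_0|b|_1$, then $\Var_W(\theta)\le d^2\rho_0$.
\end{lemma}

\begin{proof}
Put $b_j=M^{9j/4}b$. Suppose that, for some $0\le j\le k$ and $\rho\in\{\rho_0,1/8\}$, there is a function $\theta:\T\to[-1,1]$ with
\begin{equation}\label{desc}
\Ro_{M^{k-j}}(\theta)\ge\rho,\qquad\cD_{b_j}(\theta)\le\gamma\rho|b_j|_1 .
\end{equation}
We will show that $j<k$, and that (\ref{desc}) holds for another function, with $j+1$ in place of $j$ and with $\rho=1/8$. This cannot continue for ever.
So (\ref{desc}) is impossible for $j=0$ and $\rho=\rho_0$, and the lemma follows from (\ref{rough}).

Let $W^*$ be the cube of side $3R$ concentric with $W$, and let $b'=M^{9(j+1)/4}R^{-5/2}\one_{W^*}$. The pair $(b_j,b')$ is admissible, because its total mass is
at most $CR^{d-1/4}$. Let $\theta'$ be given by Proposition~\ref{pro:transfer}. By (\ref{T1}) and (\ref{tchoice}), the mean square of $\theta-\theta'$ on $W$ is at most
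$2C_1\gamma\rho\le\rho/16$. Hence
\[
\Ro_{M^{k-j}}(\theta')\ge\rho/4 .
\]
For $j=k$ this contradicts (\ref{T3}). So $j<k$. By (\ref{rough}), there are $e$ and $q\le M^{k-j-1}\le R/2$ for which the normalized sum in the definition of
$\Ro(\theta')$ is at least $\rho/(4M^2)$. For $|y|_\infty<R$ we have $W+y\subset W^*$. Translation covariance and (\ref{T2}) then give
\begin{equation}\label{transl}
\cD_{b_{j+1}}(\theta'(\,\cdot+y))\le2\gamma\rho|b_j|_1 .
\end{equation}

Put $J=\lceil3\cdot2^{d+4}M^2/\rho\rceil\le2^{d+6}M^2/\rho$. Choose vectors $y_1,\ldots,y_J$ with $|y_i|_\infty<R$, signs $\varsigma_1,\ldots,\varsigma_J$, and an angle $\phi$,
all independently and uniformly at random. We define
\[
\Xi_x:=\frac12\sum_{i=1}^J\varsigma_i\,\theta'_{x+y_i},\qquad\theta''_x:=\cos(\Xi_x+\phi).
\]
The cosine is a contraction, and the cross terms vanish in the average over the signs. Hence (\ref{transl}) gives
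\begin{equation}\label{meanD}
\E\,\cD_{b_{j+1}}(\theta'')\le\E\,\cD_{b_{j+1}}(\Xi)\le2^{d+5}M^2\gamma|b_j|_1=\frac1{64}\cdot\frac\gamma8|b_{j+1}|_1 .
\end{equation}
Fix $x\in W$, and put $\delta=\frac12(\theta'_{x+y_1+qe}-\theta'_{x+y_1})\in[-1,1]$. The point $x+y_1$ is uniform on a set of at most $2^d|W|$ points which contains $W$.
So $\E\delta^2\ge2^{-d-4}\rho/M^2$. Since $0\le\cos\delta\le1-\delta^2/3$, we get
\[
\E(\theta''_{x+qe}-\theta''_x)^2=1-(\E\cos\delta)^J\ge1-e^{-1}\ge\frac12 .
\]
At least half of the points $x\in W$ have $x+qe\in W$. Thus $\Ro_{M^{k-j-1}}(\theta'')$ has mean at least $1/4$. It is at most $4$, so it is at least $1/8$ with probability
at least $1/32$. By (\ref{meanD}), $\cD_{b_{j+1}}(\theta'')$ exceeds $\gamma|b_{j+1}|_1/8$ with probability at most $1/64$. Some realization of $\theta''$ therefore has both
required properties.
\end{proof}

\subsection{Twists between distant cubes}

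In the rest of the proof, $F$ and $\cD$ refer to the static response if $d\ge3$, and to the equal-time response if $d=2$. We write $F^{\rm st}$ and $\cD^{\rm st}$ for the static
response in any dimension.

\begin{pro}\label{pro:stiff}
Assume {\rm(\ref{hyp})}. Let $R_0\le|x_+-x_-|_\infty\le2D$, $W_\pm=x_\pm+[0,R_0)^d$ and $b=KR_0^{-d}(\one_{W_+}+\one_{W_-})$. Then
$\cD_b(\one_{W_+})>\gamma|b|_1$.
\end{pro}

\begin{proof}
Put
\[
R_j=M^jR_0,\qquad W_\pm^j=x_\pm+[0,R_j)^d,\qquad b_j=32^jKR_j^{-d}(\one_{W_+^j}+\one_{W_-^j}).
\]
Write $\theta[W]$ for the mean of $\theta$ on $W$. Suppose that the assertion fails. Then for $j=0$ there is $\theta:\T\to[-1,1]$ with
\begin{equation}\label{asc}
\theta[W_+^j]-\theta[W_-^j]\ge1,\qquad\cD_{b_j}(\theta)\le\gamma|b_j|_1 .
\end{equation}
We show that (\ref{asc}) passes from $j$ to $j+1$, with a new function, as long as $R_j\le2d|x_+-x_-|_\infty$. This is a contradiction, because the difference of the two means
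is at most $2d|x_+-x_-|_\infty/R_j$. All the cubes that occur have sides at most $4dMD=M'D/3$.

Since $32\le M^{1/8}$, we have $|b_j+b_{j+1}|_1\le66K(R_j/R_0)^{1/8}\le R_j^{1/4}$. So $(b_j,b_{j+1})$ is an admissible pair of $R_j$-fields.
Let $\theta'$ and $\zeta$ be given by Proposition~\ref{pro:transfer}. By (\ref{T1}), the mean square of $\theta-\theta'$ on each of $W_\pm^j$ is at most $4C_1\gamma=1/64$.
Using also (\ref{T2}), we have
\begin{equation}\label{asc2}
\theta'[W_+^j]-\theta'[W_-^j]\ge3/4,\qquad\cD_{b_{j+1}}(\theta')\le2\gamma|b_j|_1 .
\end{equation}

The state $\varphi=\langle\cdots\rangle_\zeta$ satisfies $\cE(\varphi)\le R_j^{d-11/4}$. For $d\ge3$ this follows from (\ref{stat}), which gives $\cE(\varphi)\le R_j^{1/4}$.
For $d=2$ it follows from (\ref{eqcost}), which gives $\cE(\varphi)\le CR_j^{-3/2}$. Let $W$ be one of $W_\pm^{j+1}$, and put $b^\circ=R_{j+1}^{-5/2}\one_W$.
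Then $\cE(\varphi)\le t^3|b^\circ|_1$, because $R_0$ is large. By (\ref{T4}), the mean of $|\varphi(\Phi_x)-m_0e^{it\theta_x'}|$ on $W$ is at most $4C_1t^3$.
We use $\varphi$ as a trial state in (\ref{varp}). Together with (\ref{Taylor}), and (\ref{upper}) for the pair $(b^\circ,0)$, this gives
\begin{equation}\label{cheap}
\frac{t^2}2\cD^{\rm st}_{b^\circ}(\theta')\le F^{\rm st}(b^\circ)-F^{\rm st}(b^\circ e^{it\theta'})+Ct^3|b^\circ|_1\le C_2t^3|b^\circ|_1 .
\end{equation}
By (\ref{tchoice}) and Lemma~\ref{lem:Poincare}, the variance of $\theta'$ on $W_\pm^{j+1}$ is at most $d^2\rho_0=1/(64M^d)$.

Put $a_\pm=\theta'[W_\pm^{j+1}]$. The cube $W_\pm^j$ fills a fraction $M^{-d}$ of $W_\pm^{j+1}$, so $|\theta'[W_\pm^j]-a_\pm|\le1/8$. By (\ref{asc2}), $a_+-a_-\ge1/2$.
Let $\phi$ be the affine function with $\phi(a_\pm)=\pm1$, truncated to take values in $[-1,1]$. Its Lipschitz constant is at most $4$. The means of $\phi\circ\theta'$ on
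$W_\pm^{j+1}$ are within $1/2$ of $\pm1$, and
\[
\cD_{b_{j+1}}(\phi\circ\theta')\le32\gamma|b_j|_1=\gamma|b_{j+1}|_1 .
\]
Thus $\phi\circ\theta'$ satisfies (\ref{asc}) for $j+1$.
\end{proof}

\section{Long-range order}\label{sec:LRO}

We now prove Theorem~\ref{main}. Consider the statement
\begin{equation}\label{PD}
\|\Phi_x-\Phi_y\|_2\le C_3\sqrt\eta\quad\mbox{whenever }|x-y|_\infty\le D .
\end{equation}
The constant $C_3\ge1$ is determined below, and it does not depend on $\eta$ or $K$. By (\ref{I2}), the statement holds for $D=R_0$.
Suppose that it holds for some $D\ge R_0$ with $M'D\le N$. We show that it holds for $2D$.

By the triangle inequality, $\|\Phi_x-\Phi_y\|_2\le M'C_3\sqrt\eta$ up to the distance $M'D$. We take $\eta$ so small that Lemma~\ref{lem:rigid}, with
$\epsilon_1=M'C_3\sqrt\eta$, implies the hypothesis (\ref{hyp}). Let $x_\pm$ and $W_\pm$ be as in Proposition~\ref{pro:stiff}, and put $b_\pm=R_0^{-d}\one_{W_\pm}$.
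Lemma~\ref{lem:rigid} gives the upper bounds
\[
F(Kb_\pm)\le(m_0+C\eta)K,\qquad F(Kb_++Kb_-)\le(2m_0+C\eta)K .
\]
Proposition~\ref{pro:stiff} and (\ref{Taylor}) show that a small relative angle $\alpha$ between the two cubes lowers $F$ by at least $cK\alpha^2$.
By Corollary~\ref{coro:LY}(d), this extends to all angles, with a smaller $c$:
\begin{equation}\label{angle}
F(Ke^{i\alpha}b_++Kb_-)\le(2m_0+C\eta-c\alpha^2)K\quad\mbox{for }|\alpha|\le\pi .
\end{equation}

Apply Lemma~\ref{lem:loc} with $k=K$. By (\ref{loc2}), $|\psi_\pm|\le m_0+C\eta+Y/K$. By (\ref{I2}), $\|\Psi_\pm-\Phi_{x_\pm}\|_2\le\eta$. Hence
(\ref{loc1}) gives $\E|\psi_\pm|^2\ge m_0^2-C\eta$. Since $\E Y\le\eta K$, these bounds imply
\[
\E\bigl||\psi_\pm|-m_0\bigr|\le C\eta .
\]
Let $\alpha\in[-\pi,\pi]$ be the angle from $\psi_-$ to $\psi_+$, with $\alpha=0$ if one of them vanishes. In (\ref{loc2}) we take $\xi_\pm$ of modulus $K$ and parallel to $\psi_\pm$.
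Comparing with (\ref{angle}), we get
\[
c\alpha^2\le2m_0-|\psi_+|-|\psi_-|+C\eta+Y/K .
\]
Thus $\E\alpha^2\le C\eta$, and so $\E|\psi_+-\psi_-|^2\le C\eta$. By (\ref{loc1}), $\|\Psi_+-\Psi_-\|_2^2\le C\eta$. Therefore
$\|\Phi_{x_+}-\Phi_{x_-}\|_2\le C\sqrt\eta$, with a constant which does not involve $C_3$. We take $C_3$ to be at least this constant. Then (\ref{PD}) holds for $2D$.

By induction, (\ref{PD}) holds for some $D>N/M'$. Hence $\|\Phi_x-\Phi_y\|_2\le M'C_3\sqrt\eta$ for all $x,y\in\T$. Put
$\Phi_\Lambda=|\Lambda|^{-1}\sum_y\Gamma_y^-=N^{-d}\sum_x\Phi_x$. Using (\ref{I2}), we conclude that
\begin{equation}\label{final}
\bigl|\|\Phi_\Lambda\|_2-m_0\bigr|\le C\sqrt\eta .
\end{equation}
If $m_0=0$, then (\ref{final}) is immediate from (\ref{I2}). By the U(1) symmetry,
\[
(m_{\rm LRO}^{(\Lambda)})^2=2\|\Phi_\Lambda\|_2^2+O(1/|\Lambda|),
\]
and (\ref{mainbound}) follows when $\eta$ is small.

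Next, $BO=A_\zeta$ for a constant field $\zeta$ with $|\zeta|_1=2B|\Lambda|$. For the static response, convexity, (\ref{lower}) and (\ref{final}) give
\[
B\langle O\rangle_{\beta,B}\ge F^{\rm st}(\zeta)\ge2B|\Lambda|(m_0-C\sqrt\eta)\quad\mbox{if }B|\Lambda|\ge1 .
\]
For $d\ge3$, all these bounds are uniform in $\beta\ge\beta_{\rm c}$. For $d=2$, they hold for all large $\beta$ in each fixed finite system.
In both cases we may let $\beta\to\infty$. This completes the proof. \qed

\appendix

\section{Proof of Proposition~\ref{pro:XY}}\label{app:XY}

We use the standard facts that $\cG$ is compact and that almost all ergodic components of a state in $\cG$ belong to $\cG$ \cite{BR}.
Let $\omega_1,\omega_2\in\cG$ be ergodic. After a U(1) rotation, $m_j:=\omega_j(S_0^-)\ge0$. We will show that $m_1=m_2$.

Consider two copies of the XY model, with spins $S_{1,x}$ and $S_{2,x}$. At each site we use the basis
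\[
|0\rangle=|{\downarrow\downarrow}\rangle,\qquad|2\rangle=|{\uparrow\uparrow}\rangle,\qquad
|\mathsf t\rangle=\frac{|{\uparrow\downarrow}\rangle+|{\downarrow\uparrow}\rangle}{\sqrt2},\qquad
|\mathsf s\rangle=i\,\frac{|{\uparrow\downarrow}\rangle-|{\downarrow\uparrow}\rangle}{\sqrt2}.
\]
We call $0$ and $2$ {\it blanks}, and $\mathsf s$ and $\mathsf t$ {\it letters}. The blanks have charges $0$ and $2$, and the letters have charge $1$. The operators
\[
\mathsf a^\dagger:=\frac{S_1^++S_2^+}{\sqrt2}=|\mathsf t\rangle\langle0|+|2\rangle\langle\mathsf t|,\qquad
\mathsf b^\dagger:=i\,\frac{S_1^+-S_2^+}{\sqrt2}=|\mathsf s\rangle\langle0|+|2\rangle\langle\mathsf s|
\]
have non-negative entries. Apart from the diagonal $\mu$-term, the doubled Hamiltonian $H^{(2)}$ is the sum over bonds of
$-(\mathsf a_x^\dagger\mathsf a_y+\mathsf b_x^\dagger\mathsf b_y+{\rm h.c.})$. This is minus the adjacency matrix of the following {\it moves} on a bond:
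a blank and a letter are exchanged, or the two different blanks, in either order, are converted to or from $\mathsf{ss}$ or $\mathsf{tt}$.

\begin{lemma}\label{lem:conn}
Let $V$ be a cube of side at least $4$. Suppose that two configurations on $V$ have the same total charge and the same parity of the number of letters $\mathsf s$,
and that each has at least two blanks. Then they are connected by moves in $V$.
\end{lemma}

\begin{proof}
Two conversions exchange adjacent blanks $0$ and $2$, so a blank can be exchanged with any neighbour. Suppose that adjacent sites $x,y$ carry letters. Complete them to a unit square
$x,y,y',x'$ in $V$. The set $V\setminus\{x,y\}$ is connected, so exchanges within it bring two blanks to $x'$ and $y'$. We exchange the two letters by moving them around the square,
restore the order of the two blanks, and undo the first sequence of exchanges. Hence every permutation can be realized. We can now convert pairs of equal letters into blanks, until at most
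one $\mathsf s$ and one $\mathsf t$ remain. The number of symbols of each kind is then determined by the charge and the parity.
\end{proof}

\begin{lemma}\label{lem:pos}
Let $\omega$ be a translation invariant state of minimal energy density for $H^{(2)}$. If $\xi$ and $\xi'$ are connected by moves in $V$, then
$\Rea\omega(|\xi'\rangle\langle\xi|)\ge0$.
\end{lemma}

\begin{proof}
For a positive semidefinite matrix $\varrho$ on the configurations in $V$, put
\[
\mathcal P(\varrho):=\sum_{\{\chi,\chi'\}}\bigl(\sqrt{\varrho_{\chi\chi}\varrho_{\chi'\chi'}}-\Rea\varrho_{\chi\chi'}\bigr),\qquad
\mathcal N_q\varrho:=(1-q)\varrho+q\,4^{-|V|}\Tr\varrho\cdot1 .
\]
The sum runs over pairs related by one move, and each of its terms is non-negative. We claim that, for any $\epsilon>0$, there is $q\in(0,1)$ such that
\begin{equation}\label{Pineq}
\mathcal P(\mathcal N_q\varrho)\ge\frac q\epsilon\,(-\Rea\varrho_{\xi\xi'}-\epsilon\Tr\varrho)\quad\mbox{for all }\varrho\ge0 .
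\end{equation}
Otherwise there are $q_j\to0$ and $\varrho_j\to\varrho$ of trace one with $\Rea\varrho_{\xi\xi'}\le-\epsilon$ and $\mathcal P(\mathcal N_{q_j}\varrho_j)\le q_j/\epsilon$.
In particular $\varrho_{\xi\xi}>0$. Suppose that $\varrho_{\chi\chi}>0=\varrho_{\chi'\chi'}$ for a pair related by one move. Let $a_j$ and $a_j'$ be the corresponding diagonal entries of
$(1-q_j)\varrho_j$. The term of this pair in $\mathcal P(\mathcal N_{q_j}\varrho_j)$ is at least
\[
\sqrt{a_j}\,\Bigl(\sqrt{a_j'+4^{-|V|}q_j}-\sqrt{a_j'}\Bigr).
\]
Divided by $q_j$, this tends to infinity, which is impossible. So the diagonal of $\varrho$ is positive on the connected component of $\xi$. Write $\varrho$ as a Gram matrix.
Since $\mathcal P(\varrho)=0$, the vectors along any path of moves are positive multiples of one another. Thus $\varrho_{\xi\xi'}>0$, a contradiction. This proves (\ref{Pineq}).

Tile a large cube $\Omega$ with translates of $V$. Let $\tilde\varrho$ be obtained from the density matrix of $\omega$ on $\Omega$ by applying the channel $\mathcal N_q$ in every tile.
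For $H^{(2)}$ on $\Omega$, the energy of $\tilde\varrho$ exceeds the lowest eigenvalue by at most $Cq|\Omega|+C|\partial\Omega|$. Compare $\tilde\varrho$ with the unit vector whose components are
the square roots of the diagonal entries of $\tilde\varrho$. This gives
\[
\sum_{\rm tiles}\ \sum_\sigma\mathcal P(\langle\sigma|\tilde\varrho|\sigma\rangle)\le Cq|\Omega|+C|\partial\Omega| ,
\]
where $\sigma$ runs over the configurations outside the tile. For a given tile, $\langle\sigma|\tilde\varrho|\sigma\rangle=\mathcal N_q\varrho^\sigma$, where the matrices $\varrho^\sigma\ge0$ add up to
the density matrix of $\omega$ on the tile. We apply (\ref{Pineq}) and let $\Omega\nearrow\ze^d$. The result is
$-\Rea\omega(|\xi'\rangle\langle\xi|)\le\epsilon+C|V|\epsilon$, and $\epsilon$ is arbitrary.
\end{proof}

Choose an ergodic component $\omega$ of $\omega_1\otimes\omega_2$ with minimal energy density and with $\omega(S_{j,0}^-)=m_j$. Almost every component has these properties, because the block
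averages converge to $m_j$ in mean square. The density of blanks in $\omega$ is positive. Indeed, every move has a blank before or after it, so a state without blanks has zero energy, whereas the minimal
energy density is negative.

For four distinct sites, let $X=\mathsf a_x\mathsf a_{x'}\mathsf b_y^\dagger\mathsf b_{y'}^\dagger$. It has non-negative entries, and it preserves the charge and the parity. Let $\Pi_V$ be the projection onto
the configurations with at least two blanks in $V$ outside these four sites. By Lemmas~\ref{lem:conn} and \ref{lem:pos}, $\Rea\omega(X\Pi_V)\ge0$. By ergodicity, $\omega(\Pi_V)\to1$ as $V\nearrow\ze^d$.
Hence $\Rea\omega(X)\ge0$. We average the four sites over a large cube and use ergodicity again. This gives
\[
0\le\Rea\bigl[\omega(\mathsf a_0)^2\,\omega(\mathsf b_0^\dagger)^2\bigr]=-\frac14(m_1^2-m_2^2)^2 .
\]
So $m_1=m_2$. By the ergodic decomposition, their common value is $m_0$.

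For each $\omega\in\cG$, the same decomposition shows that $\omega(\Phi^{(\ell)\dagger}\Phi^{(\ell)})$ is at least $m_0^2$ and tends to $m_0^2$. By convexity it decreases along $\ell=2^k$, and Dini's theorem makes
this convergence uniform on $\cG$. For general $\ell$, the operator $\Phi^{(\ell)}$ is within $C2^k/\ell$ in norm of an average of translates of $\Phi^{(2^k)}$. This proves Proposition~\ref{pro:XY}.

Finally, let $\mu=0$. In a translation invariant state on a torus, convexity bounds $\langle\Phi^{(\ell)\dagger}\Phi^{(\ell)}\rangle$ from below by $|\Lambda|^{-2}\sum_{x,y}\langle S_x^+S_y^-\rangle$.
A limit point of the ground states on tori belongs to $\cG$. Hence the theorem of \cite{KLS} implies $m_0(0)>0$.

\section{Proof of the inequality (\ref{vac})}\label{app:vac}

The operator $H_W^0$ commutes with all $P_y$. On the subspace where exactly the sites of $V\subset W$ are singly occupied, it acts as the XY Hamiltonian on $W\setminus V$. Take a ground state of the latter with
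non-negative components in the basis of up and down spins. It suffices to construct a state of the XY model on $W$ whose energy is lower by $c|V|$.

Put an up or a down spin on each site of $V$. The new bonds have zero expectation. If $\mu\ne0$, the favourable choice gains $|\mu|$ per site, and we are done.

Let $\mu=0$. Choose $V_0\subset V$ with mutual distances at least $4$ and $|V_0|\ge c|V|$, and choose a neighbour $y\in W$ of each $x\in V_0$. Fix the spins on $V\setminus V_0$ arbitrarily.
Choose the spin at $x\in V_0$ so that it differs from the spin at $y$ with probability at least $1/2$. If it is up, apply to the pair $(x,y)$ the isometry
\[
|{\uparrow\downarrow}\rangle\mapsto\cos\alpha\,|{\uparrow\downarrow}\rangle+\sin\alpha\,|{\downarrow\uparrow}\rangle,\qquad
|{\uparrow\uparrow}\rangle\mapsto|{\uparrow\uparrow}\rangle,
\]
with a small $\alpha>0$. If it is down, use the same formula with up and down interchanged. The new vector has non-negative components. The bond $\{x,y\}$ now has energy at most $-\frac12\sin2\alpha$, and the other bonds
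at $x$ have non-positive energy. The energies of the other bonds at $y$ are multiplied by $\cos\alpha$. So each pair gains at least $\frac12\sin2\alpha-2d(1-\cos\alpha)>0$.

\section{Proof of Lemma~\ref{lem:loc}}\label{app:loc}

Let $A_1,\ldots,A_4$ be the real and imaginary parts of $\Psi_\pm$. Each is a sum of on-site terms whose norms are at most $R^{-d}$ and add up to at most $1$. They commute with the $U$-term. Hence
\begin{equation}\label{comm}
\|[A_j,A_l]\|\le CR^{-d},\qquad\|[A_j,[A_j,H]]\|\le CR^{-d}.
\end{equation}
Let $1/\nu$ be a large integer. We measure $A=A_j$ with the Kraus operators
\[
M_s=(2\pi\nu^2)^{-1/4}e^{-(A-s)^2/4\nu^2},\qquad s\in\mathbb R,
\]
and record the point of $\nu\ze\cap[-1,1]$ nearest to $s$. The averaged channel is
\[
\mathcal N(X)=\int ds\,M_sXM_s=\E\,e^{i\xi A}Xe^{-i\xi A},
\]
where $\xi$ is a centred Gaussian variable of variance $1/(4\nu^2)$. It does not decrease the entropy, and
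\begin{equation}\label{chan}
\|\mathcal N(X)-X\|\le\frac1{8\nu^2}\|[A,[A,X]]\| .
\end{equation}
Since $\int ds\,M_s(A-s)^2M_s=\nu^2$, the mean variance of $A$ in the states conditioned on the record is at most $3\nu^2$.

We start from the Gibbs state and measure $A_1,\ldots,A_4$ in turn. This produces states $\varphi_s$ with probabilities $q_s$, indexed by at most $J=(2/\nu+1)^4$ records. Their average is denoted by $\overline\varphi$.
We put $\psi_\pm=\varphi_s(\Psi_\pm)$. The variance is concave in the state. By (\ref{comm}) and (\ref{chan}), each later measurement thus raises the mean variance of $A_j$ by at most $CR^{-d}/\nu^2$. By the same bounds,
$|\overline\varphi(A_jA_l)-\langle A_jA_l\rangle|\le CR^{-d}/\nu^2$. The Schwarz inequality for covariances now gives
\[
\bigl|\E\,\overline{\psi_a}\psi_{a'}-\langle\Psi_a^\dagger\Psi_{a'}\rangle\bigr|\le C(\nu^2+R^{-d}/\nu^2).
\]
This is at most $\eta$ if we choose $\nu$ small, depending on $\eta$, and then $R_0$ large.

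For the static response, put $Y=\cE(\varphi_s)$. Then (\ref{loc2}) is (\ref{varp}). We have $\E S(\varphi_s)\ge S(\overline\varphi)-\log J$, and $S(\overline\varphi)$ is at least the entropy of the Gibbs state. Hence
\[
\E Y\le CR^{-d}/\nu^2+T\log J\le\eta\min\{1,R^{d-5/2}\}
\]
for large $R_0$ and small $T$. For $d=2$ we have used $T\le N^{-2}\le R^{-2}$.

For the equal-time response, put $Y=\log(2/q_s)$. Then $\E Y\le\log(2J)\le\eta K$ if $K$ is large, depending on $\eta$. Let $A=A_\zeta$ with $\zeta=\xi_+b_++\xi_-b_-$ and $|\xi_\pm|\le K$. It is a linear combination of
$A_1,\ldots,A_4$. By (\ref{comm}) and (\ref{chan}), $|\overline\varphi(e^A)-\langle e^A\rangle|\le1$ once $R_0$ is large, depending on $K$ and $\nu$. Since $\langle e^A\rangle\ge1$, Jensen's inequality gives
\[
2\langle e^A\rangle\ge\overline\varphi(e^A)\ge q_s\,e^{\varphi_s(A)} .
\]
This is (\ref{loc2}). \qed

\end{document}
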